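\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\eps}{\varepsilon}
\begin{document}
\title{Frameworks with forced symmetry in three-space:\\ the half-turn}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We characterize, combinatorially, the generic bar-joint frameworks in three-space that are rigid under forced half-turn symmetry. The characterization is a min-max formula for the rank of an arbitrary colored graph, and it yields a deterministic polynomial time algorithm. The case of trivial colors is the recently proved rank formula for generic rigidity in three-space, which we do not assume. The main step shows that a vertex of degree at most five in a circuit has a rigid neighborhood.
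\end{abstract}

\section{Introduction}

A \emph{half-turn framework} is a finite structure of rigid bars and ball joints in $\R^3$ that is carried to itself by the rotation through $\pi$ about a line, and has no joint on that line. The symmetry is \emph{forced}: a motion has to maintain it, along with the lengths of the bars. The framework is \emph{rigid} if all it can do is slide along the line and turn about it. Bricard's line-symmetric octahedra are the classical flexible examples, and protein dimers are the standard application \cite{SW}.

\subsection{Algebraic setup and combinatorial model}

Let $V$ be a set of $2n$ \emph{vertices} with a fixed-point-free involution $\gamma$. An \emph{edge} $xy$ is the $\gamma$-orbit of a pair of distinct vertices, and a \emph{graph} is a set of edges. Equivalently, it is a $\mathbb Z/2\mathbb Z$-colored graph on the $n$ vertex orbits. The edge joining $x$ to $\gamma x$ is a \emph{loop}. We write $N(x)$ for the set of vertices adjacent to $x$. The \emph{degree} of $x$ is $|N(x)|$, plus one if there is a loop at $x$, so the degrees of the orbits add up to $2|G|$. Deleting a vertex means deleting its orbit. For $X\subset V$, the graph $K(X)$ consists of all edges $xy$ with $x,y\in X$.

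Let $\gamma$ act on $\R^3$ by $\operatorname{diag}(-1,-1,1)$, and let $\mathbf p:V\to\R^3$ be a generic equivariant map. The \emph{rank} $r(G)$ is the rank of the system
\begin{equation}\label{orbit}
\langle \mathbf p_x-\mathbf p_y,\mathbf u_x-\mathbf u_y\rangle=0\qquad(xy\in G)
\end{equation}
in an unknown equivariant $\mathbf u$. Independent graphs and circuits are those of this matroid. The generic framework is rigid exactly when $r(G)=3n-2$ \cite{AR,SW}.

\subsection{Main theorems}

A \emph{shelling} is a possibly empty sequence $\mathcal X=(X_1,\dots,X_t)$ of sets of at least five vertices, in which each $X_j$ has at most four vertices in $\bigcup_{i<j}(X_i\cup\gamma X_i)$. Put $h(X)=\frac32|X|-2$ if $\gamma X=X$, and $h(X)=3|X|-6$ otherwise. Define
\[
\val_G(\mathcal X)=\Big|G\setminus\bigcup_jK(X_j)\Big|+\sum_j\Big(h(X_j)-\Big|K(X_j)\cap\bigcup_{i<j}K(X_i)\Big|\Big).
\]

\begin{theorem}\label{main}
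For every graph $G$, the rank $r(G)$ is the minimum of $\val_G(\mathcal X)$ over all shellings. In particular, a generic half-turn framework is minimally rigid if and only if its graph $G$ has $3n-2$ edges and $\val_G(\mathcal X)\ge 3n-2$ for every shelling.
\end{theorem}

Sparsity counts alone do not suffice. Let $X_1=\{x,\gamma x,a,b,c\}$ and $X_2=\{x,\gamma x,a',b',c'\}$, and obtain $G$ from $K(X_1)\cup K(X_2)$ by deleting the loop and adding $aa'$. Then $G$ has $19=3\cdot7-2$ edges and no subgraph is overbraced, but $\val_G(X_1,X_2)=18$.

\begin{theorem}\label{alg}
The rank $r(G)$ can be computed in deterministic polynomial time.
\end{theorem}

\subsection{Vertices of small degree}

A circuit has at most $3n-1$ edges, so it has a vertex of degree at most five. Both theorems are derived from the following one.

\begin{theorem}\label{local}
If $x$ has degree at most five in a circuit $C$, then every infinitesimal motion of $C$ moves $x$ and its neighbors as a rigid body.
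\end{theorem}

\subsection{Roadmap and novelty}

Linear algebra leaves two ways for Theorem \ref{local} to fail (Section \ref{s:motions}). The five neighbors of $x$ may be forced to move affinely, or two independent pairs of distances may be forced to change in a common ratio, which we call a \emph{double lever}. Section \ref{s:affine} shows that the neighbors of an affine vertex have large degree. Section \ref{s:levers} shows that the vertices on which the ratio of a double lever depends also have large degree, and excludes both failures by discharging. Section \ref{s:rank} deduces the main theorems.

The new work is in Sections \ref{s:affine} and \ref{s:levers}. There are two trivial motions instead of six, so the graph carrying a double lever can have average degree exactly six, and every vertex has to be accounted for. The proof uses that orbits have two points and that no four vertices are coplanar. It does not settle any other point group.

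\subsection{History and related work}

In the plane, generic rigidity with forced symmetry was characterized by Malestein and Theran for rotations, reflections and orientation-preserving crystallographic groups \cite{MT1,MT2}; see also \cite{JKT,B}. In three-space, necessary counts are known for bar-joint frameworks \cite{SW}, and characterizations for body-bar and body-hinge frameworks \cite{ST}. We know of no earlier characterization for arbitrary bar-joint frameworks in $\R^3$ under a non-trivial group.

Without symmetry, a formula of the shape of Theorem \ref{main} goes back to conjectures of Dress. Clinch, Jackson and Tanigawa \cite{CJT} proved it for the cofactor matroid, and the proof of Graver's conjecture by Jackson and Tanigawa \cite{JT} transfers it to $\R^3$. A polynomial time algorithm followed \cite{Alg}. We do not use \cite{JT}, and we have not been able to compare its proof with ours, so there may be overlap in method.

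Several ideas are borrowed. Reduction at a vertex of degree five is the program of Tay and Whiteley \cite{TW}, and affine motions of five points appear as an obstruction to it in \cite{Cr}. Quadrics enter as in \cite{BR}, and stress kernels as in \cite{Co}. Shellings and the outline of Section \ref{s:rank} follow \cite{CJT}, with a random ordering argument in the style of Vill\'anyi (see \cite{JJV}). The passage from Theorem \ref{main} to Theorem \ref{alg} is that of \cite{Alg}.

\section{Motions and stresses}\label{s:motions}

\subsection{Homogeneous coordinates}

Let $\gamma=\operatorname{diag}(-1,-1,1,1)$, with eigenspaces $E_\pm$ and projections $\pi_\pm$, and write $y_\pm=\pi_\pm y$. Give each vertex a vector $P_x$ of four indeterminates, subject only to $P_{\gamma x}=\gamma P_x$. Let $\F$ be the field they generate over $\R$, and $\F_R$ the subfield not involving the orbits of the vertices in $R$. Points, lines and planes are projective, and we identify $x$ with the point $P_x$.

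A \emph{velocity} $U$ assigns covectors $U_x\in(\F^4)^*$ with $U_{\gamma x}=U_x\gamma$. Its \emph{strains} are
\[
d_{xy}(U)=U_x(P_y)+U_y(P_x).
\]
The space $M(G)$ of \emph{motions} is defined by $d_{xx}=0$ for all $x$ and $d_{xy}=0$ for $xy\in G$. After scaling, the substitution $P_x=(\mathbf p_x,1)$, $U_x=(\mathbf u_x,-\langle \mathbf p_x,\mathbf u_x\rangle)$ turns this into \eqref{orbit}.

We call $U$ \emph{rigid} on a set $X$ of at least three vertices if all strains within $X$ vanish. Then $U_x=B(P_x,\cdot)$ on $X$ for a unique skew form $B$, the \emph{twist}. The \emph{trivial} motions have a $\gamma$-invariant twist, and they form a space of dimension two. The \emph{rank} of a quantity depending linearly on $U$ is the dimension of its space of values.

\subsection{General position}

Quadrics, meaning quadratic forms on $\F^4$, split under $\gamma$ into \emph{even} and \emph{odd} ones, of dimensions six and four.

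\begin{lemma}\label{gp}
\begin{itemize}
\item[(a)] Any four vertices are linearly independent. The plane through three vertices contains neither $E_+$ nor $E_-$.
\item[(b)] Any nine vertices impose independent conditions on quadrics. Any five vertices other than $x$ impose independent conditions on the six-dimensional space of quadrics singular at $x$.
\item[(c)] A non-trivial relation $\sum\xi_j\otimes P_j=0$ over at most five distinct vertices has five non-zero parallel factors $\xi_j$.
\item[(d)] A line defined over $\F_x$ that meets the line through $x$ and $\gamma x$ is $E_+$ or $E_-$.
\end{itemize}
\end{lemma}
\begin{proof}
Two orbits give a basis of each $E_\pm$, which proves (a), and (c) follows. For (b), an orbit imposes one generic condition on even quadrics and one on odd quadrics, and nine vertices contain at most four orbits. The remaining vertices are generic. The second statement concerns conics through five points, no three collinear. In (d), the Pl\"ucker vector of the line is decomposable and has no component in $E_+\otimes E_-$.
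\end{proof}

\subsection{Stresses and levers}

A \emph{stress} of $G$ is a $\gamma$-invariant symmetric matrix $\Omega$, supported on $G$ and the diagonal, with $\sum_{x,y}\Omega_{xy}d_{xy}=0$. Equivalently, $\Omega P=0$. A circuit has one stress up to scale, and it is non-zero on every edge.

A \emph{lever} of $H$ with \emph{ratio} $\rho\in\F^\times$ is a triple $(a,b;p)$ of distinct vertices such that
\[
\eps=d_{ap}-\rho\,d_{bp}
\]
vanishes on $M(H)$ and $\delta=d_{bp}$ does not. The \emph{lever edges} $ap,bp$ are then distinct and not in $H$. A \emph{double lever} is a pair of levers $(a,b;p_1),(a,b;p_2)$ with the same ratio, for which $\delta_1,\delta_2$ are independent on $M(H)$.

If $H$ is independent, a lever determines a unique circuit in $H+ap+bp$. We scale its stress so that the lever edges contribute $\eps$ to $\sum\Omega_{xy}d_{xy}$, and put $g_x=\frac14\,\partial\rho/\partial P_x$. Differentiating $\sum\Omega_{xy}d_{xy}=0$ with respect to $P_x$ gives the following.

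\begin{lemma}\label{kernel}
For the stress of a lever, $(\Omega U)_x=\delta(U)g_x$ whenever $d_{yz}(U)=0$ for all pairs in the support of $\Omega$ other than the lever edges. For any stress, $\Omega U=0$ whenever the strains of $U$ vanish on the whole support.\qed
\end{lemma}

\subsection{Differentiating along a motion}

Fix an invertible real symmetric matrix $\beta$ commuting with $\gamma$, by default the identity. A velocity $U$ defines a derivation of $\F$ by $D_UP_x=\beta U_x^T$, and every derivation arises in this way. With $\ell_{xy}=P_x^T\beta^{-1}P_y$ we have $D_U\ell_{xy}=d_{xy}(U)$.

\begin{lemma}\label{flow}
\begin{itemize}
\item[(a)] Let $M$ be defined by the vanishing of some strains. Suppose that $d_e\ne0$ and $d_f=\kappa d_e$ on $M$. Then $D_U\kappa=0$ for all $U\in M$ with $d_e(U)=0$.
\item[(b)] Let $U$ be rigid on four vertices, with twist $B$, and let $\eta$ be a covector with $D_U(\eta(P_y))=0$ at each of them. If $\eta(P_z)=0$, then $\eta\beta(U_z-B(P_z,\cdot))^T=0$.
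\end{itemize}
\end{lemma}
\begin{proof}
(a) Choose $U'\in M$ with $d_e(U')=1$. The bracket $[D_U,D_{U'}]$ comes from a member of $M$ and kills $\ell_e$, so it kills $\ell_f$. Its value on $\ell_f$ is $D_U\kappa$.

(b) Write $P_z=\sum c_yP_y$ over the four vertices. Then $\beta(U_z-B(P_z,\cdot))^T=\sum(D_Uc_y)P_y$. Now differentiate $\sum c_y\eta(P_y)=0$.
\end{proof}

\subsection{Adding a vertex of small degree}

The \emph{link} $L(x)$ is $N(x)$ if $x$ has no loop, and $(N(x)\cup\gamma N(x))\setminus\{x,\gamma x\}$ otherwise. A motion is \emph{rigid around $x$} if it is rigid on $\{x\}\cup N(x)\cup L(x)$. If all motions are, then replacing $x$ by $K(L(x))$ does not change the motions of the other vertices.

Let $M$ be a space of velocities on the orbits other than that of $x$, defined over $\F_x$ and satisfying $d_{yy}=0$. A \emph{local dependency} is a non-trivial combination of the strains of the edges at $x$ that vanishes for all $U\in M$ and all $U_x$ with $d_{xx}=0$.

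\begin{lemma}\label{types}
Suppose $x$ has degree at most five, and each of its edges occurs in a local dependency. Then $x$ has at least four edges (or none), and one of the following holds.
\begin{itemize}
\item[\bf(R)] Every extension of a member of $M$ to a motion of these edges is rigid around $x$.
\item[\bf(L)] $N(x)=\{1,\dots,5\}$, and for some $\rho\neq0$ we have $d_{1k}=\rho d_{2k}$ on $M$ for $k=3,4,5$. Any two of these $d_{2k}$ are a basis for the strains within $N(x)$.
\item[\bf(A)] $|N(x)|=5$, and each $U\in M$ is \emph{affine} on $N(x)$: there is a bilinear form $A$ with $U_j=A(P_j,\cdot)$. The quadrics $S(y)=A(y,y)$ span at least two dimensions and have no common factor. The linear relation among the five $P_j$ gives a local dependency.
\end{itemize}
In cases (L) and (A), the local dependency is unique up to scale. The members of $M$ that extend form a hyperplane, defined by a combination of strains within $N(x)$, and some of them are not rigid on $N(x)$.
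\end{lemma}
\begin{proof}
Put $X=P_x$. Three edges are independent by Lemma \ref{gp}(a).

Suppose $x$ has a loop and three more neighbors. Extend $U$ linearly to their plane, and let $W$ be the point of this plane on the line through $X,\gamma X$. The dependency says $U_W(X)=0$. Here $W$ is generic in the plane and $X$ is generic in the span of $W_+,W_-$, so $U_W(W_\pm)=0$ identically. Thus the triangle is rigid, and the odd quadric $B(y_-,y_+)$ of its twist vanishes on its plane. A linear factor of a non-zero odd quadric vanishes on $E_+$ or $E_-$. So this quadric is zero, the twist is trivial, and (R) holds.

Now let there be no loop. Write $X=\sum c_jP_j$, and regard the strains within $N(x)$ as a symmetric form $d$ with zero diagonal. With four neighbors the dependency says $d(c,c)=0$ for generic $c$, giving (R). With five, scale so that $\sum P_j=0$. A member of $M$ extends exactly when $d(c,c)=d(c,\mathbf 1)=0$, and local dependencies correspond to relations between these two functionals. If $d$ has rank at most one on $M$, we get (R). Otherwise $d(c,\mathbf 1)=\kappa\,d(c,c)$ for some $\kappa$, and the last assertions of the lemma follow.

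If $\kappa=0$, then $\sum U_j=0$, and we get (A) unless the quadrics have a common factor. If $\kappa\ne0$, the denominator of $1/\kappa$ divides all the linear forms $d(\cdot,\mathbf 1)$. These span at least two dimensions, so $1/\kappa$ is linear. It remains to treat $d(c,c)=\varphi(c)\psi(c)$, with $\varphi$ fixed, $\psi(\mathbf 1)=0$, and $\psi$ of rank at least two. Since $\varphi_j\psi_j=0$, the support of $\varphi$ has size one or two. Size two gives (L). With size one, the other four neighbors are rigid, and the unique local dependency misses an edge.
\end{proof}

\section{Affine vertices}\label{s:affine}

\subsection{The setting}

In this section $C$ is a circuit with stress $\Omega$. Either $C=H+ap+bp$ is the circuit of a lever of $H$, or there is no lever, in which case $H=C$ and $\eps,\delta,g$ are zero. A vertex $x$ is \emph{ordinary} if $g_x=0$ and $x$ is not in the orbit of $a$, $b$ or $p$.

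For a set $R$ of ordinary vertices, let $M_R$ be the space of motions of $H-R$ with $\eps=0$. It is defined over $\F_R$. If $g_p=0$ and $p$ is not in the orbit of $a$ or $b$, we also allow $p\in R$, and then omit the condition $\eps=0$.

An ordinary vertex $x$ of degree five is \emph{affine} if $(x,M_x)$ is of type (A). For a non-empty set $\A$ of affine vertices in distinct orbits, let $M^\A$ be defined by the equations of $M(H)$ other than $d_{ww}=0$, $w\in\A$.

\begin{lemma}\label{free}
Each $U\in M^\A$ satisfies $\eps=0$ and $\Omega U=\delta(U)g$. For $w\in\A$, it is affine on $N(w)$, say with form $A_w$ and quadric $S_w$, and $U_w=-A_w(\cdot,P_w)$. Restriction identifies $M^{\{w\}}$ with $M_w$. The tuple $(S_w)_{w\in\A}$ has rank at least $|\A|+1$ on $M^\A$.
\end{lemma}
\begin{proof}
Row $w$ of $\Omega$ gives a local dependency. So it is the relation among the neighbors, and $\Omega_{ww}=0$. Hence $\eps=0$ on $M^\A$ and Lemma \ref{kernel} applies. Row $w$ of $\Omega U=\delta(U)g$ says that $U$ is affine on $N(w)$, and the edges at $w$ then say that $U_w=-A_w(\cdot,P_w)$.

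Any dependency among the equations of $M(H)$ is a multiple of $\Omega$. So the functionals $d_{ww}=-2S_w(P_w)$ are independent on $M^\A$. Their common kernel $M(H)$ is a hyperplane of $M^{\{w\}}$, and $S_w$ does not vanish on it.
\end{proof}

The rest of the section proves the next statement.

\begin{prop}\label{nbrs}
Assume that no graph with fewer orbits than $C$ has a double lever. Let $x$ be affine and $i\in N(x)$.
\begin{itemize}
\item[(a)] If $i$ is ordinary, it has degree at least seven in $C$.
\item[(b)] If $i$ is ordinary and has degree seven, at most five of its edges lead to affine vertices.
\item[(c)] Suppose $i=p$ is not in the orbit of $a$ or $b$, has $g_p=0$, and has degree at most four in $H$. Then $\gamma p\notin N(x)$, and $d_{aj}=\rho d_{bj}$ on $M_{\{x,p\}}$ for all $j\in N(x)\setminus\{p\}$.
\end{itemize}
\end{prop}

\subsection{Rows}

Put $Y=P_i$, and let $\A\ni x$ be a set of affine neighbors of $i$. Let $M=M_{\A\cup\{i\}}$, and let $K\subset M$ be the restriction of $M^\A$. The space $M$ does not depend on $Y$, but $K$ does. A \emph{row} is a functional on $M$ that vanishes on $K$. It is \emph{linear} if it has the form $V(Y)$, for a linear map $V$ from $M$ to covectors defined over $\F_i$. We call $x$ \emph{single} or \emph{double} according to the number of edges between the orbits of $x$ and $i$.

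\subsubsection{Single vertices}
Let $T=N(x)\setminus\{i\}$. The equations $A(P_j,\cdot)=U_j$, $j\in T$, define $A$ and $S$ on all of $M$. On $K$ we have $U_i=A(Y,\cdot)$. So $S(Y)$ is a row. It is non-zero, since $Y$ is generic, and therefore $S$ has rank at least three on $M$. An edge from $i$ to a vertex $k$ of $H-\A-i$ gives the linear row $V_k(Y)$, where
\begin{equation}\label{Vk}
V_k=U_k+A(\cdot,P_k),\qquad V_k(P_j)=d_{jk}\ \ (j\in T),\qquad V_k(P_k)=S(P_k).
\end{equation}
A loop gives the row $A(Y,\gamma Y)$. If $i=p$, the equation $\eps=0$ gives $(V_a-\rho V_b)(Y)$.

\begin{lemma}\label{honest}
If $V_k(U)=0$ for $q\in\{4,5\}$ given vertices $k$, then $S$ lies in a fixed space of dimension at most $6-q$, defined over $\F_i$.
\end{lemma}
\begin{proof}
The quadric $S$ vanishes on $T$ and at each $k$, and it is singular at $k$ if $k\in T$. With at most one such coincidence, use Lemma \ref{gp}(b). Quadrics through $T$ that are singular at two of its vertices form a space of dimension one.
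\end{proof}

\begin{lemma}\label{single}
Let $x$ be single.
\begin{itemize}
\item[(a)] On no subspace defined over $\F_i$ and containing $K$ is $S(Y)$ a multiple of a linear row.
\item[(b)] Suppose $K$ has codimension two and some linear rows $V_k(Y)$ span two dimensions. Then, over $\F_i$, there are a pair $V=(V^1,V^2)$ of maps to covectors, a pair $\alpha$ of independent covectors, and pairs of scalars $c_k$, with
\[
V_k=c_k\cdot V,\qquad S(y)=\alpha(y)\cdot V(y),\qquad K=\ker V(Y).
\]
The rank of $V$ is at least four, and each non-trivial combination of $V^1,V^2$ has rank at least two.
\end{itemize}
\end{lemma}
\begin{proof}
(a) If $S(Y)=\varphi(Y)V(Y)$, then $V$ has rank at least two. The denominator of $\varphi$ divides all values of $V$, so $\varphi$ is linear. It is a common factor of the quadrics, contrary to (A).

(b) The maps $U\mapsto(V_k(y))_k$ form a linear space of matrices of rank at most two, parametrized by $y$. By the classification of such spaces \cite{EH}, one of four things happens over the algebraic closure.
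\begin{enumerate}
\item They have a common kernel of codimension two. Then $K$ is independent of $Y$, so $S=0$ on $K$.
\item They map a fixed hyperplane into a fixed line. Then $K$ lies in the hyperplane, contrary to the proof of (a).
\item They have a common kernel of codimension three, and induce the skew $3\times3$ matrices. Then $S$ vanishes on this kernel, and has rank at most one on $K$.
\item Their images lie in a fixed two-dimensional space.
\end{enumerate}
Only the last is possible. It gives $V$ and the $c_k$, and a combination of rank at most one would put us in the second case. Since $S$ vanishes on $\ker V$, the map $V$ has rank at least two on $K$, and at least four on $M$.

Write $S(Y)=\alpha(Y)\cdot V(Y)$, with $\alpha$ rational of degree one. Along a pole of $\alpha$, all $2\times2$ minors of $V(y)$ vanish. If this happens on an irreducible quadric, the minors are proportional and $V$ has rank two. If it happens on a plane, the maps $V(y)$ on that plane have a common one-dimensional image or a common hyperplane in their kernels. Then a combination of $V^1,V^2$ has rank at most one, or $V$ has rank at most three. So $\alpha$ is linear. Its entries are independent because there is no common factor.
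\end{proof}

\subsubsection{Double vertices}
Let $T=N(x)\setminus\{i,\gamma i\}$, and extend $U$ linearly to the plane of $T$. Write $Y=sW_++tW_-$, where $W$ is a generic point of this plane and $s,t$ are further indeterminates. Affinity and equivariance give, on $K$,
\[
U_i=u:=sU_W\pi_++tU_W\pi_-.
\]
Let $e=(e_+,e_-)$ be the pair of conics $e_\pm(W)=U_W(W_\pm)$. The equation $d_{ii}=0$ and an edge $ik$ give the rows
\[
r_0=s^2e_+(W)+t^2e_-(W),\qquad r_k=s\,r_k^+(W)+t\,r_k^-(W),
\]
where $r_k^\pm(W)=U_k(W_\pm)+U_W(\pi_\pm P_k)$.

\begin{lemma}\label{double}
On $K$, the pair $e$ determines $S_x$. On $M$, it has rank at least three, and $r_0\ne0$. Suppose that, on a subspace defined over $\F_i$, a non-zero functional $s\,r^+(W)+t\,r^-(W)$ with $r^\pm$ linear in $W$ is a multiple of $r_0$. Then, on that subspace, $e_\pm(W)$ and $r^\pm(W)$ are all multiples of $r(W)$, for one $r\in\{r^+,r^-\}$.
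\end{lemma}
\begin{proof}
As in the proof of Lemma \ref{types}, $e$ determines the motion of $T$ up to a trivial one. So it determines $S_x$, and has rank at least two on $K$. The second sentence follows. Let $\kappa$ be the multiplier in the last statement. If $e_+(W),e_-(W)$ were independent, both $\kappa s^2$ and $\kappa t^2$ would be linear in $s,t$, forcing $\kappa=0$. So they span a line that does not depend on $s,t$, and it contains $r^\pm(W)$.
\end{proof}

\subsection{Proof of Proposition \ref{nbrs}(a) and (c)}

Take $\A=\{x\}$, and in (a) suppose that $i$ has degree at most six. Let $m$ be the number of edges of $H-x$ at $i$, plus one if $i=p$. The space $M_x$ is cut out of $M\oplus(\F^4)^*$ by $m+1$ equations and projects injectively to $K$. So $K$ has codimension at most $m-3$. There is a non-zero row, and hence $m\ge4$. In (c), this forces $x$ to be single, $m=4$, and $i$ to have no loop.

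\subsubsection{The vertex $x$ is double}
Then $m=4$, there is no loop, and each of the four rows $r_k$ is a multiple of $r_0$. If one is non-zero, Lemma \ref{double} gives $e_\pm=\varphi_\pm r$. Then $r$ has rank three, and $\varphi_\pm$ are linear. Since $U_j(P_j)=0$, the form $\varphi_++\varphi_-$ vanishes on $T$, and so is zero. Thus every $S_x$ contains the plane of $T$, contrary to (A).

So $U_k(\pi_\pm P_j)+U_j(\pi_\pm P_k)=0$ for all $j\in T$ and the four neighbors $k$. Both sets meet two orbits. Hence there is a $\gamma$-invariant form $A'$ with $U_j=A'(P_j,\cdot)$ and $U_k=-A'(\cdot,P_k)$. The even quadric $A'(y,y)$ determines $e$. It vanishes on four orbits, or else it is singular at both vertices of an orbit and vanishes on another. Either way it has rank at most two, contrary to Lemma \ref{double}.

\subsubsection{The vertex $x$ is single and $m=4$}
Now $K=\ker S(Y)$, and all linear rows are zero by Lemma \ref{single}(a). For $i=p$, this and \eqref{Vk} prove (c). For ordinary $i$ without a loop, it contradicts Lemma \ref{honest}.

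Suppose there is a loop, so that $V_k=0$ for three neighbors. We have $A(Y,\gamma Y)=\kappa S(Y)$, and $\kappa$ is independent of $Y$ because the quadrics have no common factor. So $A(y,(\gamma-\kappa)y')$ is skew. If $\kappa\neq\pm1$, it follows that $S$ is odd. As $T$ meets two orbits, $S$ has rank at most two.

If $\kappa=\pm1$, then $S$ lies in the seven-dimensional space of quadrics containing a line $E\in\{E_+,E_-\}$. Any five vertices impose independent conditions on this space: to avoid one of them, take the plane through $E$ and a vertex from another orbit, together with the plane through the remaining three. So $S$ has rank at most two if some $k$ is outside $T$. Otherwise $S$ is singular at three vertices of $T$, and is zero. All these cases contradict rank at least three.

\subsubsection{The vertex $x$ is single, $m=5$, and the $V_k(Y)$ span at most one dimension}
A space of matrices of rank at most one has a common hyperplane in its kernels or a common image. In the first case all $V_k$ vanish on $K$, contrary to Lemma \ref{honest}. So $V_k=c_kV$ for one map $V$, and by the same lemma two coefficients $c_k,c_{k'}$ are non-zero.

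On $K\cap\ker V$, the quadric $S$ lies in a space of dimension at most one defined over $\F_i$, and vanishes at $Y$, so it is zero. Hence $V$ has rank at least two on $K$, at least three on $M$, and at least two on $M\cap\ker\delta=M(C-x-i)$. Choose $j,j'\in T$ with $V(P_j),V(P_{j'})$ independent on this last space. By \eqref{Vk}, $(k,k';j)$ and $(k,k';j')$ form a double lever of $C-x-i$, contrary to assumption.

\subsubsection{The vertex $x$ is single, $m=5$, and the $V_k(Y)$ span two dimensions}
Apply Lemma \ref{single}(b). The form $B(y,y')=A(y,y')-V(y)\cdot\alpha(y')$ is skew. With $\xi_k=c_k-\alpha(P_k)$, we have
\begin{equation}\label{rel}
U_j-B(P_j,\cdot)=V(P_j)\cdot\alpha\quad(j\in T),\qquad U_k-B(P_k,\cdot)=\xi_k\cdot V.
\end{equation}
So the tensors $\alpha(P_j)\otimes P_j$ and $\xi_k\otimes P_k$ lie in the annihilator of $V(M)$, which has dimension at most four. The non-zero ones sit at distinct vertices: if $j=k$ and both tensors are non-zero, then $V(P_j)$ has rank at most one, and by \eqref{rel} so does $\xi_k\cdot V$. There are at most four non-zero ones, since otherwise Lemma \ref{gp}(c) makes a combination of $V^1,V^2$ vanish.

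The line $\alpha=0$ contains at most two vertices of $T$. If all $\xi_k\cdot V(Y)$ vanish, then $U_i=B(Y,\cdot)$ extends $U$ to $M_x$. Since $K$ has codimension two, the $\xi_k$ therefore span $\F^2$. It follows that $T=\{1,2,3,4\}$, with exactly $1,2$ on the line, and that exactly two $\xi_k$ are non-zero. These two are not parallel, and the four non-zero tensors span the annihilator.

On $M^{\{x\}}$, the vertex $i$ and the three neighbors with $\xi_k=0$ form a set that is rigid with twist $B$. Also $U_3-B(P_3,\cdot)=f(U)\eta$, where $\eta$ is the plane through $1,2,3$ and $f$ is a functional. If $f$ vanished on $K$, then $\F^2\otimes P_3$ would lie in the span of $\F^2\otimes Y$ and the four tensors. Lemma \ref{gp}(c) excludes this, because the two $\xi_k$ are not parallel.

Choose $U\in K$ with $f(U)=0$ and $V\ne0$. For $y$ in the rigid set, $d_{3y}=\eta(P_y)f$. Scale $\eta$ so that one of these values $\eta(P_y)$ is $1$. By Lemma \ref{flow}(a), $D_U$ kills them all, for every choice of $\beta$. By Lemma \ref{flow}(b), the covectors $V(P_1)\cdot\alpha$ and $V(P_2)\cdot\alpha$ vanish on all the vectors $\beta\eta^T$. These vectors span $\F^4$ by Lemma \ref{gp}(a). So $V$ vanishes at $P_1,P_2,P_3,Y$, a contradiction.\qed

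\subsection{Proof of Proposition \ref{nbrs}(b)}

Suppose at least six edges at $i$ lead to affine vertices. Let $\A\subset N(i)$ represent their orbits, and let $\nu$ of its members be double. Let $k$ be the non-affine neighbor, if there is one. By (a), no two affine vertices are adjacent.

After eliminating $U_w$, each $w\in\A$ leaves one equation. With the edge $ik$ and $d_{ii}=0$, this gives $8-\nu$ equations on $M\oplus(\F^4)^*$, and they are dependent. So $K$ has codimension at most $3-\nu$. Since there is a non-zero row, $\nu\le2$. There are at least $6-2\nu$ single vertices, and we take $x$ to be one of them. The \emph{basic} linear rows are $V_k(Y)$ and the entries of $(A_w-A)(Y,\cdot)$ for single $w$.

\subsubsection{A bound in the presence of a double vertex}
Fix a double vertex, with its $e$ and $u$. Let $M_0\subset M$ be defined over $\F_i$. Suppose that the basic rows vanish on $M_0$, and that every row is a multiple of $S(Y)$ on $M_0$. We claim:
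\begin{quote}
$(*)$ The pair $(S,e)$ has rank at most four on $M_0$. If the rank is four, then the neighbors of this double vertex and of all single vertices lie in two orbits besides that of $i$.
\end{quote}
The entries of $\Delta=A(Y,\cdot)-u$ are rows of the form $s\,r^+(W)+t\,r^-(W)$. If $\Delta=0$ on $M_0$, then $A(W_\pm,\cdot)=U_W\pi_\pm$. So $S$ is even, determines $e$, and vanishes at all the neighbors in question outside the orbit of $i$. This gives $(*)$.

Otherwise $S(Y)$ and $r_0$ are multiples of a non-zero entry of $\Delta$. If $r_0\neq0$ on $M_0$, Lemma \ref{double} shows that $(S,e)$ is determined by a linear form $r$ on a plane, and has rank at most three. If $r_0=0$, then $e=0$, so $u$ comes from a trivial motion and $\Delta$ is linear in $Y$. Then $S$ has rank at most one, or has a fixed linear factor. As $S$ vanishes at four independent points, its rank is at most three. This proves $(*)$.

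\subsubsection{The case $\nu=2$}
Here $K=\ker S(Y)$, and the basic rows vanish by Lemma \ref{single}(a). So $(*)$ applies to $M_0=M$, and $(S,e)$ has rank at most three on $K$. But it determines the quadrics of two single vertices and a double one, contrary to Lemma \ref{free}.

\subsubsection{The case $\nu=1$}
The basic rows are not all zero. Otherwise the five equations from $k$ and the single vertices would involve only $U_i-A(Y,\cdot)$, giving a stress of $C$ that misses the double vertex.

Suppose they span two dimensions. By Lemma \ref{single}(b), the quadrics of all single vertices are determined by a pair $V$. On $K$, this pair vanishes at $Y$ and is annihilated by at least two non-zero tensors $\alpha(P_j)\otimes P_j$. So it has rank at most four, while Lemma \ref{free} requires five.

Suppose they span one dimension. Then they vanish on a subspace $M_0$, defined over $\F_i$, of codimension at most four. By Lemma \ref{single}(a), $K$ is cut out by $S(Y)$ and one basic row, so $(*)$ applies. The triple $(U\bmod M_0,S,e)$ determines all $S_w$ on $K$, and so has rank at least six there. It also determines the two rows defining $K$, so it has rank at least eight on $M$. By $(*)$, the neighbors of $\A$ lie in two orbits besides that of $i$. The motion of these two orbits has four parameters modulo trivial motions and determines all $S_w$. This contradicts rank six.

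\subsubsection{The case $\nu=0$}
Regard $U_y$ as a covector-valued function on $M^\A$, and put $z_y=(P_y,U_y)$. Lemma \ref{free} gives $\sum_y\Omega_{iy}z_y=0$. Let $\Pi$ be the span of the $z_y$ with $\Omega_{iy}\neq0$. It has dimension at most seven, and at most six if $\Omega_{ii}=0$.

For $w\in\A$, we have $z_w=\tau_w(P_w)$, where $\tau_w(y)=(y,-A_w(\cdot,y))$. Away from $w$, the space $M^\A$ is defined over $\F_w$, since the equations at $w$ can be replaced by affinity on $N(w)$. As $P_w$ is generic and $z_w$ lies in the span of the other $z_y$, the space $\Pi$ contains the whole image of $\tau_w$. Finally, any $(0,V)\in\Pi$ has $V(Y)=0$, by the equations at $i$.

\paragraph{Suppose $\Omega_{ii}\ne0$.}
Let a dot denote the derivative of $P_i$ in a constant direction $y$, and put $\sigma(y)=-\Omega_{ii}^{-1}\sum_j\dot\Omega_{ij}z_j\in\Pi$. Differentiating $\Omega P=0$ once shows that $\sigma(y)=(y,B(y,\cdot))$ for a bilinear $B$. Differentiating twice and pairing with $U$ gives $\sum_j\dot\Omega_{ij}U_j(y)=0$; the term in $\ddot\Omega$ vanishes because $\rho$ does not depend on $P_i$. So $B$ is skew.

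Comparing $\tau_w$ with $\sigma$ gives $S_w(y)=\alpha_w(y)\cdot V(y)$. Here $\alpha_w$ is a triple of fixed covectors, and $V$ is a triple of covector-valued functions vanishing at $Y$, the same for all $w$. By Lemma \ref{free}, $V$ has rank at least seven out of a possible nine. Its annihilator in $\F^3\otimes(\F^4/Y)$ thus has dimension at most two, and contains $\alpha_w(P_j)\otimes P_j$ for $j\in N(w)\setminus\{i\}$.

Any three non-zero tensors of this kind at distinct vertices are independent. Also $\alpha_w$ spans at least two dimensions, by (A). So for each $w$ exactly two are non-zero, they span the annihilator, and their first factors span the image of $\alpha_w$. This image is therefore the same for all $w$. Hence $(S_w)_w$ has rank at most $6-2=4$, a contradiction.

\paragraph{Suppose $\Omega_{ii}=0$.}
Comparing with $\tau_x$ gives a pair $V$ vanishing at $Y$ such that
\[
A_w(y',y)=A(y',y)+V(y')\cdot\alpha_w(y),\qquad V_k=c\cdot V.
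\]
So $(S,V)$, which lies in a space of dimension $10+6$, determines all $S_w$. Since $S$ has rank at most five on $K$, some $A_w$ differs from $A$. Put $T'=N(w)\setminus\{i\}$, so that $T'\ne T$.

Each $j\in T\cup T'\cup\{i\}$ gives an equation expressing $S(P_j)$ in terms of $V$. Their $S$-parts are independent by Lemma \ref{gp}(b). Each of the at most three $j\in T\cap T'$ gives $V(P_j)\cdot\alpha_w=0$, and so one more independent equation. Thus $(S,V)$ has rank at most $16-9=7$. This contradicts Lemma \ref{free} if $|\A|=7$.

If $|\A|=6$, it is enough to get a tenth equation from $k$. For $k\notin T\cup T'$, use $S(P_k)=c\cdot V(P_k)$: at most nine vertices and the generic point $Y$ impose independent conditions on $S$. For $k\in T\cup T'$, the equation $V_k=c\cdot V$ expresses the gradient of $S$ at $P_k$ in terms of $V$. By Lemma \ref{gp}(b) and the genericity of $Y$, the $S$-parts now span at least $\min(|T\cup T'|+4,10)\geq|T\cup T'|+2$ dimensions, which is one more than before.\qed

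\section{Double levers and circuits}\label{s:levers}

We prove Theorem \ref{local} in the following form, by a simultaneous induction on $n$.

\begin{prop}\label{ind}
For all $n$:
\begin{itemize}
\item[$(\mathrm C_n)$] Every motion of a circuit on at most $n$ orbits is rigid around each vertex of degree at most five.
\item[$(\mathrm D_n)$] No graph on at most $n$ orbits has a double lever.
\end{itemize}
\end{prop}

Both are vacuous for $n=1$. Assume $(\mathrm C_{n-1})$ and $(\mathrm D_{n-1})$. Then Proposition \ref{nbrs} applies to all circuits on at most $n$ orbits.

\subsection{Proof of $(\mathrm C_n)$}

Suppose the statement fails at a vertex $v$ of a circuit $C$. Apply Lemma \ref{types} to each vertex $w$ of degree at most five, with $M=M(C-w)$. Type (L) would give a double lever of $C-w$. So $v$ is affine, and every such $w$ is affine or of type (R).

Suppose $w$ is of type (R). By Proposition \ref{nbrs}(a), it is not adjacent to the orbit of $v$. A strain around $w$ is defined over $\F_v$ and vanishes on the hyperplane $S_v(P_v)=0$ of $M(C-v)$. This hyperplane is not defined over $\F_v$, since $S_v$ has rank at least two. So all motions of $C-v$ are rigid around $w$. Replace $w$ by $K(L(w))$. The vertex $v$ is still of type (A), so its five edges lie in a circuit on fewer orbits with a motion that is not rigid around $v$. This contradicts $(\mathrm C_{n-1})$.

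Thus all vertices of degree at most five are affine. Give each orbit its degree minus six as a charge, and let each affine orbit take $1/5$ along each of its edges. By Proposition \ref{nbrs}, orbits of degree six pay nothing and those of degree seven pay at most $1$. An orbit of degree $D\ge8$ pays at most $D/5<D-6$. So $|C|\ge3n$, which is impossible for a circuit.\qed

\subsection{A minimal double lever}

Suppose that $(\mathrm D_n)$ fails for $H$, with levers $(a,b;p_m)$, $m=1,2$, and ratio $\rho$. We may take $H$ independent. Let $C_m$, $\Omega^m$, $\eps_m$, $\delta_m$ belong to the two levers, and let $J=C_1\cup C_2$. Deleting the other edges of $H$, we may assume that $J$ consists of $H$ and the four lever edges. By $(\mathrm D_{n-1})$ it meets all $n$ orbits. Since $\dim M(H)\ge4$,
\begin{equation}\label{count}
|J|\le3n.
\end{equation}
Choose $U^1,U^2\in M(H)$ dual to $\delta_1,\delta_2$. By Lemma \ref{kernel},
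\begin{equation}\label{grad}
\Omega^1U^1=\Omega^2U^2=g,\qquad\Omega^1U^2=\Omega^2U^1=0.
\end{equation}
Let $Z=\{x:g_x\ne0\}$. An edge is \emph{common} if it lies in both circuits, and \emph{private} otherwise.

\subsubsection{Vertices on which the ratio depends}

\begin{lemma}\label{Z}
Each $x\in Z$ has at least three common edges, and degree at least six in $J$. If it has a private edge, its degree is at least seven.
\end{lemma}
\begin{proof}
We establish three facts, each also true with the circuits exchanged.

\emph{1. There are three common edges at $x$.} A motion $U$ of $C_1\cap H$ is a multiple of $U^1$ plus a motion of $C_1$. The first summand is killed by $\Omega^2$ and the second by $\Omega^1$. Since these matrices are symmetric, \eqref{grad} gives $\sum_yg_y\beta U_y^T=0$, that is,
\begin{equation}\label{const}
D_U\rho=0,
\end{equation}
for every $\beta$. So this functional of $U$ is a combination of the equations of $C_1\cap H$, and likewise of $C_2\cap H$. As $H$ is independent, it is a combination of the $d_{yy}$ and the strains of common edges. Therefore $x$ and its neighbors along common edges span all the vectors $\beta g_x^T$, and hence $E_+$ or $E_-$. Now use Lemma \ref{gp}(a).

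\emph{2. If $x$ has degree at most five in $C_2$, the private edges of $C_1$ contribute at least two to its degree.} Let $F$ consist of $x$ and its neighbors in $C_2$. By $(\mathrm C_n)$, the strains within $F$ are multiples of $\delta_2$ on $M(H)$. In particular $U=U^1$ is rigid on $F$, with some twist $B$. If the claim fails, at most one neighbor $z$ in $C_1$ lies outside $F$, and
\[
0\ne g_x=(\Omega^1U)_x=\Omega^1_{xz}\,(U_z-B(P_z,\cdot)).
\]
So $g_x(P_z)=0$. Since $\Omega^2U=0$, the matrix $D_U\Omega^2$ is a stress of $C_2$. It vanishes on $ap_2$, so it is zero. For $y\in F$ we have $g_x(P_y)=\sum_j\Omega^2_{xj}d_{jy}(U^2)$, which is killed by $D_U$ by Lemma \ref{flow}(a). Lemma \ref{flow}(b) now gives $g_xg_x^T=0$. This is impossible in the formally real field $\F$.

\emph{3. If $x$ meets no lever edge of $C_2$, its degree in $C_2$ is not four.} Otherwise write $P_x=\sum c_jP_j$ over its four neighbors, and let $d$ be their strain matrix. On the motions of $(C_2\cap H)-x$, the functional $d(c,c)$ is a non-zero multiple of $\eps_2$. The strains of $ap_2,bp_2$ are independent there, because $\rho\notin\F_x$. So
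\[
d=d_{ap_2}Q_1-d_{bp_2}Q_2,\qquad\rho=Q_2(c,c)/Q_1(c,c),
\]
with $Q_1,Q_2$ symmetric matrices over $\F_x$ with zero diagonal. Take motions $U',U''$ over $\F_x$ dual to those two strains. The motion $U=\rho U'+U''$ has strain matrix $Q=\rho Q_1-Q_2$, so it extends to $x$.

Let $\Gamma$ be the Gram matrix of the four neighbors. Then $D_U\Gamma=Q$ and $D_U(\Gamma c)=0$. Differentiating $Q(c,c)=0$ and using \eqref{const} gives
\[
(\rho D_UQ_1-D_UQ_2)(c,c)-2c^TQ\Gamma^{-1}Qc=0.
\]
The left side is a polynomial in $\rho$ and $c$ over $\F_x$. Regard $\rho$ as an indeterminate. This polynomial is then divisible by $Q(c,c)/\varphi(c)$, where $\varphi$ is the greatest common divisor of the quadrics $Q_1,Q_2$.

That divisor vanishes at a coordinate vector $v$ with $Qv\ne0$. Indeed, if $\varphi$ is constant, take any non-zero column of $Q$. If $\varphi$ is linear, take a coordinate in its support, and use that the diagonal of $Q$ is zero. At $c=v$ the first term vanishes, leaving $(Qv)^T\Gamma^{-1}(Qv)=0$. This is a non-trivial sum of squares, a contradiction.

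Finally, let $x$ have degree at most six in $J$. If it has no private edge, its degree is six by 2. Suppose it has a private edge in $C_1$. By 2, it has degree four in $C_2$. By 3, it then has a private edge in $C_2$. So 2 applies to both circuits, and with 1 the degree is at least $2+2+3$.
\end{proof}

\subsubsection{Ordinary vertices of small degree}
Call a vertex \emph{special} if its orbit contains $a$, $b$, $p_1$ or $p_2$.

\begin{lemma}\label{low}
A non-special vertex $x\notin Z$ of degree at most five in $J$ lies in just one of the two circuits, and is affine in it.
\end{lemma}
\begin{proof}
Apply Lemma \ref{types} to the space $M$ of motions of $H-x$ with $\eps_1=\eps_2=0$. In type (R), replacing $x$ by $K(L(x))$ gives a smaller double lever. So the local dependency is unique, and a circuit containing $x$ contains all five edges. If both circuits did, $(\mathrm C_n)$ would make $M(H)\cap\ker\delta_1$ and $M(H)\cap\ker\delta_2$ rigid around $x$. These span $M(H)$, which is not rigid around $x$. So, say, $x$ is only in $C_1$, and $M$ is the kernel of $\eps_1$ on $M(H-x)$. In type (A) we are done, since row $x$ of $\Omega^1$ is the relation among the neighbors.

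Suppose the type is (L), with ratio $\rho'$. On $M(H-x)$ we have $d_{1k}-\rho'd_{2k}=\kappa_k\eps_1$ for $k=3,4,5$. If two $\kappa_k$ vanish, $H-x$ has a double lever. So two are non-zero. For each of them, the graph $H-x+1k+2k$ has motion space $M\cap\ker d_{2k}$. By $(\mathrm D_{n-1})$, the functionals $\delta_1,\delta_2$ are dependent there, so $d_{2k}$ lies in their span on $M$. Then the functional defining the hyperplane $M(H)\subset M$ also lies in their span. This contradicts their independence on $M(H)$.
\end{proof}

From now on, \emph{affine} refers to the vertices in this lemma.

\subsubsection{Special vertices}
Scaling $P_a$ or $P_b$ shows that $a,b\in Z$ unless $b=\gamma a$. So a special orbit outside $Z$ either meets all four lever edges, or contains just one $p_m$ and meets two.

\begin{lemma}\label{special}
A special vertex $z\notin Z$ has at least three edges in $H$. Suppose that its orbit meets only two lever edges.
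\begin{itemize}
\item[(a)] If $z$ has degree four in $H$, it has no affine neighbor.
\item[(b)] If $z$ has degree three in $H$, its five edges in $J$ are private and lead to $Z$.
\end{itemize}
\end{lemma}
\begin{proof}
We may take $z=p_1$ and put $c=P_a-\rho P_b$, or take $z=a=\gamma b$ and put $c=P_{p_1}-\rho\gamma P_{p_1}$. By $\Omega^1P=0$, the point $c$ lies in the span of $z$ and its neighbors in $H$. It is defined over $\F_z$, and is a third point of the line through two non-neighbors. By Lemma \ref{gp}(a) and (d), two edges do not suffice. Now let $z=p_1$.

(a) Let $x$ be an affine neighbor. It is not in $C_2$, by Proposition \ref{nbrs}(a). So $C_2$ misses $x$, and misses $z$, which has at most three other edges. By Proposition \ref{nbrs}(c), $d_{aj}=\rho d_{bj}$ on $M(H-x-z)$ for all $j\in N(x)\setminus\{z\}$. On $M(H)$ we have $\delta_1=V_b(P_z)$, which by \eqref{Vk} is a combination of the $d_{bj}$. So some $d_{bj}$ is independent of $\delta_2$, and $H-x-z$ has a double lever.

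(b) The circuit $C_2$ misses $z$, so the edges are private. Let $k_1,k_2,k_3$ be the neighbors in $H$. Every motion of $H-z$ extends to $z$. Suppose $c$ is not in their plane. Define $B$ by $B(\cdot,P_k)=-U_k$ for these neighbors and $B(\cdot,c)=-(U_a-\rho U_b)$. Then $U_z=B(P_z,\cdot)$, and $B$ is skew because $P_z$ is generic. Hence $d_{ak}=\rho d_{bk}$. The covector $U_b-B(P_b,\cdot)$ has values $0$, $d_{bk}$, $\delta_1$ at $b$, $k$, $z$. So some $d_{bk}$ is independent of $\delta_2$, and $H-z$ has a double lever.

Thus $c$ is in the plane, and
\[
\rho=\det(P_a,P_{k_1},P_{k_2},P_{k_3})/\det(P_b,P_{k_1},P_{k_2},P_{k_3}).
\]
This depends on the orbits of $a$ and $b$, by Lemma \ref{gp}(a) when $b=\gamma a$. It depends on any other orbit among the $k$'s, since by Lemma \ref{gp}(a) and (d) the plane cannot keep passing through $c$ as that orbit moves.
\end{proof}

\subsection{Proof of $(\mathrm D_n)$}

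Give each orbit its degree in $J$ minus six. The \emph{receivers} are the affine orbits and those in Lemma \ref{special}(b). Each takes $1/5$ along each of its five edges, all of which are private. We check the final charges.

An orbit in $Z$ of degree six pays nothing, by Lemma \ref{Z}. One of degree $D\ge7$ keeps at least $D-6-(D-3)/5>0$.

Consider a non-special orbit outside $Z$. It can pay only affine neighbors. If it has one in $C_m$, it has degree at least seven in $C_m$, by Proposition \ref{nbrs}(a). So orbits of degree five or six pay nothing and end at zero. If its degree in $J$ is seven, then all its edges lie in that $C_m$, and it pays at most $1$ by Proposition \ref{nbrs}(b). Larger degrees end positive.

A special orbit outside $Z$, of degree $D\ge3$ in $H$, pays at most $D/5$. If it meets four lever edges, it keeps at least $D-2-D/5>0$. If it meets two, it ends at zero for $D=3,4$ by Lemma \ref{special}, and keeps at least $D-4-D/5\ge0$ for $D\ge5$.

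The orbit of $a$ either lies in $Z$ and has a private edge, or lies outside $Z$ and meets four lever edges. So it ends positive, and $|J|>3n$. This contradicts \eqref{count}, and proves Proposition \ref{ind} and Theorem \ref{local}.\qed

\section{Rank and rigidity}\label{s:rank}

\subsection{Necessity: the ``Maxwell direction''}

Adding an orbit with at most three edges preserves independence. So $K(X)$ is independent for $|X|\le4$. Counting rigid motions gives $r(K(X))\le h(X)$ for $|X|\ge5$. These two facts are all that the upper bound needs.

\begin{prop}\label{upper}
Let $r'$ be the rank function of a matroid on $K(V)$ in which $K(X)$ is independent for $|X|\le4$ and has rank at most $h(X)$ for $|X|\ge5$. Then $r'(G)\le\val_G(\mathcal X)$ for every shelling.
\end{prop}
\begin{proof}
The edges that $K(X_j)$ shares with its predecessors lie within four vertices of $X_j$, so they are independent. By submodularity, adding $K(X_j)$ raises the rank by at most $h(X_j)$ minus their number. Each remaining edge of $G$ adds at most one.
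\end{proof}

\subsection{Clusters}

Let $\bar G$ be the closure of $G$. A \emph{cluster} is a maximal set of at least five vertices on which every motion of $G$ is rigid. The involution permutes the clusters. A generic $U\in M(G)$ gives them pairwise distinct twists, so two clusters share at most two vertices. In particular, a cluster $X\ne\gamma X$ contains at most one full orbit. Building up $K(X)$ one orbit at a time, starting with a full orbit if there is one, shows that $r(K(X))=h(X)$ for every cluster.

\begin{lemma}\label{generate}
Every stress of $\bar G$ is a sum of stresses of the graphs $K(X)$, for clusters $X$.
\end{lemma}
\begin{proof}
It suffices to treat a circuit, by induction on its number of orbits. Take $x$ of degree at most five. By Proposition \ref{ind}, $\{x\}\cup N(x)\cup L(x)$ lies in a cluster $X$. The part of the stress on the edges at $x$ vanishes on all velocities that are rigid on $L(x)$ and have $d_{xx}=0$. So it can be completed to a stress using $K(L(x))$. Subtracting this stress of $K(X)$ removes $x$ and introduces no new orbit.
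\end{proof}

\begin{lemma}\label{private}
Let $\mathcal B$ be a non-empty $\gamma$-invariant family of sets of at least five vertices, on which a velocity $U$ is rigid with pairwise distinct twists. Then some vertex lies in exactly one member.
\end{lemma}
\begin{proof}
Suppose not, and let $F=\bigcup_{X\in\mathcal B}K(X)$ have $n'$ orbits. Order them uniformly at random. Then, with probability $1/5$, move all orbits with a loop to the front. We show that adding any orbit, with its loop and its edges to earlier orbits, raises the rank by at least three on average. This contradicts $r(F)\le3n'-2$.

Put $z_y=(P_y,U_y)$. By Lemma \ref{kernel}, each row of a stress is a relation among the $z_y$. So the gain at $x$ is at least the dimension, modulo $z_x$, of the span of the $z_y$ over the edges added. Modulo $z_x$, each member containing $x$ spans a three-dimensional space, in which any three of its other vertices are independent. Two such spaces meet in dimension at most one, since the difference of the twists is a non-zero skew form.

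Let $X$ contain $x$ but not $\gamma x$, and choose four other vertices of $X$. Let $f$ be the expected dimension spanned by the earlier ones, and $f'$ the same modulo any fixed one-dimensional subspace. If they lie in four orbits, then in the uniform order
\[
f=\tfrac15(0+1+2+3+3)=\tfrac95,\qquad f'\ge\tfrac15(0+\tfrac34+\tfrac32+2+2)=\tfrac54.
\]
If they lie in three orbits, then
\[
f=\tfrac14(0+\tfrac43+\tfrac83+3)=\tfrac74,\qquad f'\ge\tfrac14(0+1+\tfrac53+2)=\tfrac76.
\]
Suppose $x$ has no loop. Moving the looped orbits forward can only help, and in the second case it gives $f\ge8/3$ and $f'\ge5/3$. So overall $f\ge9/5$ and $f'\ge6/5$ in both cases, and two members at $x$ give an expected gain of at least three.

Suppose $x$ has a loop, and consider the uniform order. If a member $X\ne\gamma X$ contains $x,\gamma x$, then $X$ and $\gamma X$ give at least $\frac14(1+3+5+5)=\frac72$. Otherwise an invariant member contains $x$, and gives at least $\frac13(1+3+3)=\frac73$. A second member at $x$ is not invariant, since a trivial motion is determined by its value at $x$. So it omits $\gamma x$ and adds at least $\frac76$, for a total of $\frac72$ again. The gain is at least one in any order, and $\frac45\cdot\frac72+\frac15=3$.
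\end{proof}

\subsection{Proof of Theorem \ref{main}}

Take any non-empty invariant family of clusters. By Lemma \ref{private}, we can repeatedly delete the orbit of a vertex lying in just one member, until some member has at most four vertices left. That cluster shares at most four vertices with the rest of the family. Place it last, remove it and its image, and repeat. This orders representatives of the orbits of clusters as a shelling $\mathcal X$. By Lemma \ref{generate},
\[
r(G)=r(\bar G)\ge|\bar G|-\sum_j\big(|K(X_j)|-h(X_j)\big)=\val_{\bar G}(\mathcal X)\ge\val_G(\mathcal X).
\]
Proposition \ref{upper} gives the reverse inequality for every shelling.\qed

\subsection{Proof of Theorem \ref{alg}}

Let $\mathcal D$ be the universal skew field of fractions of the tensor product of three free $\mathbb Q$-algebras \cite{KVV}. Variables in different factors commute, and variables in the same factor do not. By universality, the rank of a polynomial matrix over $\mathcal D$ is at least its rank with commuting variables. Arvind, Chatterjee and Mukhopadhyay \cite{ACM} compute the rank over $\mathcal D$ of a matrix with linear entries in deterministic polynomial time.

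Let the three factors be generated by the first, second and third coordinates of orbit representatives. Let $r'(G)$ be the rank of \eqref{orbit} over $\mathcal D$, with coefficients written on the left. Then $r'\ge r$, so $K(X)$ is independent for $|X|\le4$. The three translations solve the equations of a complete graph on $X$. So do the three rotations, such as $\mathbf u=(p^2,-p^1,0)$, since different coordinates commute. These six solutions are independent, because they are so with commuting variables. Hence $r'(K(X))\le3|X|-6$, as imposing equivariance on $\mathbf u$ cannot raise the rank. Two of the six are equivariant, which gives the bound $h(X)$ for invariant $X$. By Proposition \ref{upper} and Theorem \ref{main}, $r'\le r$. So $r=r'$, and the algorithm of \cite{ACM} computes it.\qed

\end{document}
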